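\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\pt}{\partial_t}
\newcommand{\ps}{\partial_s}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\widetilde\psi}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Classification of blowup for the biharmonic map heat flow]{Classification of blowup for the critical $O(4)$-equivariant biharmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite-time singularities of the $O(4)$-equivariant extrinsic biharmonic map heat flow from $B^4$ into $S^4$, for arbitrary initial data and arbitrary time-independent boundary data.
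Exactly one bubble forms, and its scale is asymptotic to $c(T-t)^k$ for a constant $c>0$ and an integer $k\ge1$.
Every $k$ occurs.
Within the equivariant class the rate $k=1$ is stable, and the data leading to $k\ge2$ form a meagre set.
No maximum principle is available.
Instead we compare the flow with a limit equation containing a point interaction, and use a unique continuation argument in complex time.

\medskip
\noindent\textbf{Mathematics Subject Classification}\hspace{1ex}
35B44 $\cdot$ 35K35 $\cdot$ 35K55 $\cdot$ 35B60 $\cdot$ 58E20
\end{abstract}
\maketitle

\section{Introduction}

Let $B^4\subset\R^4$ be the unit ball and $S^4\subset\R^5$ the unit sphere.
The (extrinsic) biharmonic map heat flow is the $L^2$-gradient flow of $\frac12\int|\Delta u|^2\,dx$ for maps $u:B^4\to S^4$:
\begin{equation}\label{flow}
\pt u+\Delta^2u\perp T_uS^4,\qquad u\text{ and }\nabla u\text{ independent of $t$ on }\partial B^4.
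\end{equation}
The energy is scale invariant in this dimension, and singularities form by bubbling.
We consider $O(4)$-equivariant maps, which have the form
\[
u(x)=\Upsilon(\psi)(x)=\Big(\frac{x}{|x|}\sin\psi(|x|),\,\cos\psi(|x|)\Big).
\]
We normalize $\psi(0)=0$.

Cooper \cite{Cooper} proved that the only equivariant biharmonic maps from $\R^4$ into $S^4$ have the profiles
\[
q_\beta(r)=2\arctan(\beta r/2),\qquad\beta\in\R.
\]
He also found boundary data which force \eqref{flow} to blow up in finite or infinite time.
His aim was a biharmonic counterpart of the blowup theory for the equivariant harmonic map heat flow, and he left open whether blowup occurs in finite time.
In this paper we determine all finite-time singularities of the equivariant flow.

To state the results we need a phase space.
Throughout, $L^2$ and $H^j$ refer to the variable $s=\log r\in(-\infty,0)$ and the measure $ds$, unless another domain is shown.
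The space $r^\gamma H^j$ has the norm $\|r^{-\gamma}\cdot\|_{H^j}$.
Fix the values $\psi(1)$ and $\partial_r\psi(1)$, and let $\cY$ be the affine space of profiles
\[
\psi=\beta r+v,\qquad \beta\in\R,\quad v\in r^2H^4,
\]
with these boundary values, normed by $|\beta|+\|r^{-2}v\|_{H^4}$.
These profiles give maps in $H^4(B^4)$, and they include the profiles of all smooth equivariant maps with the given boundary values.
Each $\psi_0\in\cY$ generates a solution on a maximal interval $[0,T)$, which is smooth for $t>0$; see Lemma \ref{local}.

Our main result needs no assumption on the size or shape of the data.

\begin{theorem}\label{main}
Let $u=\Upsilon(\psi)$ be a maximal solution of \eqref{flow} with data in $\cY$.
Set $\beta(t)=\partial_r\psi(t,0)$ and write $\psi(t)=q_{\beta(t)}+g(t)$.
\begin{enumerate}
\item Whether or not $T$ is finite,
\[
\sup_{0\le t<T}\big(\|\pt u(t)\|_{L^2(B^4)}+\|r^{-2}g(t)\|_{H^4}\big)<\infty .
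\]
In particular $|g(t,r)|\le Cr^2$, so at most one bubble forms.
\item If $T<\infty$, then $g(t)$ converges in $H^3$ as $t\nearrow T$, and there are an integer $k\ge1$ and a constant $c_*\ne0$ such that
\[
\lim_{t\nearrow T}(T-t)^k\beta(t)=c_* .
\]
\end{enumerate}
\end{theorem}

We call $k$ the \emph{order} of the singularity.
The scale of the bubble is $2/|\beta|$, and $\|\nabla u\|_{L^\infty}=2|\beta|+O(1)$.
So the gradient blows up exactly like $(T-t)^{-k}$.
Fractional rates, logarithmic corrections, oscillating rates, and concentration faster than every power are all impossible.
The map left behind at time $T$ lies in $H^4(B^4)$, and its differential vanishes at the origin.

Our second result shows that the list of rates is sharp.
In particular, finite-time blowup does occur.

\begin{theorem}\label{exist}
For every integer $k\ge1$ there is a smooth equivariant solution of \eqref{flow}, with $\psi(t,1)=\pi$ and $\partial_r\psi(t,1)=0$, which blows up in finite time with order $k$.
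\end{theorem}

Our last result identifies the typical rate.
Let $\cB_k\subset\cY$ be the set of data which blow up in finite time with order $k$.

\begin{theorem}\label{generic}
For any boundary values, $\cB_1$ is open in $\cY$, and $T$ and $c_*$ are continuous on it.
The set $\bigcup_{k\ge2}\cB_k$ is meagre in $\cY$.
\end{theorem}

The existence and bubbling theory of the flow in dimension four is due to Lamm \cite{Lamm}, Gastel \cite{Gastel} and Wang \cite{Wang}.
Liu and Yin \cite{LiuYin} obtained finite-time blowup for certain targets with infinite fundamental group, by a topological argument which gives no rate.
We know of no published description of the blowup rates for this flow.

Much more is known for second-order equations.
For the $1$-equivariant harmonic map heat flow, Chang, Ding and Ye \cite{CDY} proved finite-time blowup.
A discrete family of rates was predicted by van den Berg, Hulshof and King \cite{BHK} and constructed by Rapha\"el and Schweyer \cite{RS1,RS2}.
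Van der Hout \cite{Hout} excluded finite-time bubble trees with the maximum principle.
T.~Kim \cite{Kim} recently excluded bubble trees by an energy method, starting from soliton resolution \cite{JL}, and also treated the radial critical heat equation in dimensions three to five.
His theorem is the closest analogue of Theorem \ref{main}(1); it does not determine the scale of the bubble.
For higher equivariance classes the scales are classified in \cite{KM,JK}, where all solutions are global.
Rates that are integer powers also appear for the critical heat equation in dimension three, where they were predicted in \cite{FHV} and constructed in \cite{dPMWZZ}.
For supercritical heat equations, classifications such as \cite{Miz} rest on intersection comparison, which is not available for \eqref{flow}.

We borrow several ideas.
Cooper's classification of the bubbles is an input.
The factorization of the linearized operator is a fourth-order version of the one used in \cite{RS1}.
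Our limit operator is a point interaction of the kind studied in \cite{AGHH}.
The induction in Section \ref{sec:rates} is modelled on the argument of Carleman and of Hartman and Wintner \cite{HW} for planar elliptic equations.
The topological shooting in Section \ref{sec:further} is Wa\.zewski's method.

The paper is organized as follows.
Section \ref{sec:flow} collects basic facts and explains the strategy.
Section \ref{sec:one} shows that there is only one bubble.
Section \ref{sec:limit} introduces the limit equation, and Section \ref{sec:rates} completes the proof of Theorem \ref{main}.
Theorems \ref{exist} and \ref{generic} are proved in Section \ref{sec:further}.
Three technical proofs are in the Appendix.

{\bf Notation.}
A prime denotes $\ps=r\partial_r$, and $|v|_j=\sum_{i\le j}|\ps^iv|$ pointwise.
A function is \emph{clamped} if $v=v'=0$ at $r=1$.
The clamped functions in $H^2$ form $H^2_0$, and $\cY_0$ is the space $\cY$ with zero boundary values.
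We put $\cH=L^2((0,1),r^3dr)$, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|v\|=\|r^2v\|_{L^2}$.
From Section \ref{sec:one} on, constants $C$ may depend on the bound $K$ introduced there.

\section{The equivariant flow}\label{sec:flow}

By \cite[Sections 2 and 3]{Cooper}, equation \eqref{flow} reduces to
\begin{gather}\label{eq}
r^4\pt\psi+F(\psi)=0,\\
\nonumber F(\psi)=\psi''''-(7+3\cos2\psi)\psi''-6\psi'^2\psi''+3\psi'^2\sin2\psi+\tfrac92\sin2\psi .
\end{gather}
The operator $F$ is odd and $\pi$-periodic in $\psi$.
We write $L_\psi$ for its linearization, and split
\[
F(\psi)=P\psi+\cN(\psi),\qquad P=(\ps^2-1)(\ps^2-9).
\]
Here $\cN$ is an entire function of $(\psi,\psi',\psi'')$, which is affine in $\psi''$ and vanishes to third order at zero.
The Fourier transform gives the following fact.
\begin{itemize}
\item[(P)] If $2\le\gamma<3$ and $f\in r^\gamma L^2$, then $Pv=f$ has a solution in $r^\gamma H^4$. Every other solution differs from it by a combination of $r^{\pm1}$ and $r^{\pm3}$.
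\end{itemize}

Equation \eqref{eq} is the gradient flow in $\cH$ of
\[
E(\psi)=\frac12\int\big(\psi''^2+\psi'^4+(10-6\sin^2\psi)\psi'^2+9\sin^2\psi\big)\,ds .
\]
With $D=D(\psi)=\|r^{-2}F(\psi)\|_{L^2}$, solutions satisfy $D=\|\pt\psi\|$ and $\frac d{dt}E=-D^2$.

\begin{lemma}\label{local}
Each $\psi_0\in\cY$ generates a unique maximal solution of \eqref{eq} in $C([0,T);\cY)\cap C^1([0,T);\cH)$.
The time $T$ is lower semicontinuous in $\psi_0$, and if $T<\infty$ then $\|\psi(t)\|_\cY\to\infty$ as $t\nearrow T$.
The map $(t,\psi_0)\mapsto\psi(t)\in\cY$ is continuous, and smooth for $t>0$.
The map $\Upsilon(\psi)$ is smooth for $t>0$.
\end{lemma}

The proof is in the Appendix.
Derivatives of $\psi$ with respect to time or to the data are clamped solutions of
\begin{equation}\label{lin}
r^4\pt z+L_\psi z=0 .
\end{equation}

\begin{theorem}[{\cite[Lemma 3.1 and Theorem 3.2]{Cooper}}]\label{cooper}
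If $F(\phi)=0$ for all $s\in\R$, and $\phi\to0$ as $s\to-\infty$, then $\phi=q_\beta$ for some $\beta\in\R$.
\end{theorem}

Each $q=q_\beta$ satisfies $q'=\sin q$.
For a general profile put $p=\psi'-\sin\psi$.
Expanding the squares shows that
\begin{equation}\label{bog}
E(\psi)=\frac12\int\big(p'^2+(9+\psi'^2+3\psi'\sin\psi)\,p^2\big)\,ds+\text{boundary terms}.
\end{equation}
Indeed, the two integrands differ by $(15\cos\psi+\cos^3\psi-\psi'^2\cos\psi)'$.
Hence, for $z\in H_0^2$ and $y=z'-z\cos q$,
\begin{gather}
\label{hessq}E''(q)[z,z]=\int\big(y'^2+(9+4\sin^2q)y^2\big)\,ds,\\
\label{fact}L_q=(\ps+\cos q)(\ps^2-9-4\sin^2q)(\ps-\cos q).
\end{gather}

\begin{lemma}\label{linear}
For $q=q_\beta$, $2\le\gamma<3$ and $v\in r^\gamma H^4(\R)$,
\[
\|r^{-\gamma}v\|_{H^4(\R)}\le C(3-\gamma)^{-1}\|r^{-\gamma}L_qv\|_{L^2(\R)},
\]
where $C$ is independent of $\beta$ and $\gamma$.
\end{lemma}

\begin{proof}
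After conjugation by $r^\gamma$ the factors in \eqref{fact} become, up to sign,
\[
\ps+\gamma\pm\cos q\qquad\text{and}\qquad 9+4\sin^2q-(\ps+\gamma)^2 .
\]
Their quadratic forms on $L^2(\R)$ are bounded below by $1$ and $9-\gamma^2$, respectively.
This gives an $L^2$ estimate for each factor.
The derivatives are then estimated from the equations, since all derivatives of $q$ are bounded independently of $\beta$.
\end{proof}

\subsection*{Strategy}
The dissipation $D$ carries the weight $r^2$, which lies strictly between the roots $r$ and $r^3$ of $P$.
As a result, a bound on $D$ leaves room for only one bubble.
A lower bound for the Hessian of $E$ then shows that $D$ stays bounded along the flow.

Seen from outside, a bubble of scale $\lambda$ is the pole $2\lambda/r$ of $\pi-\psi$.
Allowing this pole gives a limit equation, in which $\lambda$ is a linear functional of the unknown and nothing singular happens at $\lambda=0$.
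The flow solves the limit equation up to an error proportional to $\lambda$.

The solution of the limit equation started at time $T-\tau$ is holomorphic on the whole disc $|t-T|<\tau$.
We can therefore apply Cauchy's formula with constants independent of the order of the Taylor expansion.
This forces $\lambda$ to vanish at $T$ to a finite integer order, as an analytic function would.

\section{One bubble}\label{sec:one}

Suppose that $\psi(0)=0$ and $E(\psi)\le K$.
The energy controls $\int|\psi'\sin\psi|\,ds$ and $\|\psi'\|_{H^1}$.
So for every interval $J\subset(-\infty,0)$ of length one,
\begin{equation}\label{unit}
|\psi|_1\le C,\qquad\|\psi\|_{H^4(J)}\le C\big(1+\|F(\psi)\|_{L^2(J)}\big).
\end{equation}

\begin{lemma}\label{elliptic}
Let $\psi\in\cY$, with any boundary values, and let $E(\psi)\le K$.
Set $\beta=\partial_r\psi(0)$, $q=q_\beta$ and $g=\psi-q$.
Then $\|r^{-2}g\|_{H^4}\le C(K)(1+D)$.
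\end{lemma}

\begin{proof}
First let $D\le1$.
We have $g\in r^2H^4$, and $F(\psi)=L_qg+O(|g|_2^2)$ by \eqref{unit}.
Let $\sigma\le0$ be the largest number such that $|g|_2\le\eps$ for $s\le\sigma$.
Multiply $g$ by a cutoff which is $1$ for $s\le\sigma-1$ and $0$ for $s\ge\sigma$, and apply Lemma \ref{linear}.
We estimate the commutator by \eqref{unit}.
If $\eps=\eps(K)$ is small, the quadratic term can be absorbed, and we obtain
\begin{equation}\label{upto}
\|r^{-2}g\|_{H^4(-\infty,\sigma)}\le Ce^{-2\sigma}.
\end{equation}

It remains to bound $\sigma$ from below.
Suppose that $\sigma_n\to-\infty$ for a sequence $\psi_n$, and translate $\sigma_n$ to $s=0$.
By \eqref{unit}, a subsequence of the translates converges in $C^3_{\rm loc}(\R)$ to a solution of $F(\phi)=0$.
The translated bubbles subconverge to a function $q_\infty$, which is $\pm\pi$ or some $q_\beta$.
By \eqref{upto}, $\phi-q_\infty=O(r^2)$ as $r\to0$.
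By Theorem \ref{cooper} and periodicity, both $\phi$ and $q_\infty$ have the form $j\pi+q_\beta$.
Such a function is determined by its expansion $j\pi+\beta r+O(r^2)$, so $\phi=q_\infty$.
But $|\phi-q_\infty|_2=\eps$ at $s=0$, a contradiction.

For general $D$ put $\rho=(1+D)^{-1/2}$.
Applying the first case to $\psi(\rho\,\cdot)$ gives the estimate on $r<\rho$.
On $r>\rho$ it follows by summing \eqref{unit} with the weight $r^{-2}$.
\end{proof}

For $z\in H_0^2$ we set $y=z'-z\cos q$ and $\|z\|_*=\|y\|_{H^1}$.
This norm depends on $\psi$ through $q$.

\begin{lemma}\label{hessian}
In the setting of Lemma \ref{elliptic}, every $z\in H^2_0$ satisfies
\begin{gather}
\label{sup}\sup|rz|^2\le2\|z\|\,\|z\|_*,\qquad \|z\|+\sup r|z|_1\le C\|z\|_*,\\
\label{hess}\big|E''(\psi)[z,z]-E''(q)[z,z]\big|\le\tfrac12\|z\|_*^2+C(1+D^2)\|z\|^2 .
\end{gather}
\end{lemma}

\begin{proof}
We have $((rz)^2)'=2(1+\cos q)(rz)^2+2r^2zy\ge-2r^2|zy|$.
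Integrating up to $r=1$ gives the first inequality in \eqref{sup}.
The second follows because $\|z\|\le\sup|rz|$.

Write the integrand of $E$ as $\frac12\psi''^2+G(\psi,\psi')$.
The function $G$ is even, and $\pi$-periodic in $\psi$.
So its third derivatives are $O(|\sin\psi|+|\psi'|)$ on bounded sets.
With $M=1+D$ we have $|g|_1\le C\min(1,Mr^2)$.
Therefore the left side of \eqref{hess} is at most
\[
C\int(|\sin q|+|g|_1)|g|_1(z^2+y^2)\,ds
\le CM\sup|rz|^2+CM^2\|z\|^2+CM\int r^2y^2\,ds,
\]
where we used $\int|\sin q|\,ds\le\pi$.
Finally,
\[
\int r^2y^2\,ds=-\int z\big((r^2y)'+r^2y\cos q\big)\,ds\le C\|z\|\,\|z\|_* .
\]
Now apply \eqref{sup} and Young's inequality.
\end{proof}

From now on $\psi$ is a maximal solution with $E(\psi_0)+D(\psi_0)\le K$, and
\[
h(t)=\sup_r r|\pt\psi(t,r)|,\qquad m(t)=1+h(t).
\]

\begin{proposition}\label{apriori}
We have
\begin{equation}\label{bounds}
\sup_{t<T}\big(D+\|r^{-2}g\|_{H^4}\big)+\int_0^T\big(\|\pt\psi\|_*^2+h^4\big)\,dt\le C.
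\end{equation}
For $0<t<T$ and $2\le\gamma<3$,
\begin{equation}\label{decay}
\|r^{-\gamma}g\|_{H^4}\le Cm\,(3-\gamma)^{-3/2}.
\end{equation}
If $T<\infty$, then $|\beta(t)|\to\infty$ and $g(t)$ converges in $H^3$ as $t\nearrow T$.
\end{proposition}

\begin{proof}
By \eqref{lin}, \eqref{hessq} and \eqref{hess},
\[
\frac d{dt}D^2=-2E''(\psi)[\pt\psi,\pt\psi]\le-\|\pt\psi\|_*^2+C(1+D^2)D^2 .
\]
Since $\int_0^TD^2\,dt\le K$, this bounds $\log(1+D^2)$, and then $\int\|\pt\psi\|_*^2\,dt$.
Lemma \ref{elliptic} and \eqref{sup} give the rest of \eqref{bounds}.

Next, $|L_qg|\le r^4|\pt\psi|+C|g|_2^2\le Cmr^3$.
At each fixed time this implies $Pg=O(r^3)$, so $g\in r^\gamma H^4$ by (P).
We cut off near $r=1$ and apply Lemma \ref{linear}.
Since $\|r^{3-\gamma}\|_{L^2}\le(3-\gamma)^{-1/2}$, we get \eqref{decay}.

Let $T<\infty$.
By \eqref{bounds} and Lemma \ref{local}, $\beta(t)\to\pm\infty$, so $q_{\beta(t)}\to\pm\pi$ in $\cH$.
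Also $\psi$ is Lipschitz in time with values in $\cH$.
Thus $g(t)$ converges in $\cH$.
It converges in $H^3$ because the embedding $r^2H^4\subset H^3$ is compact.
\end{proof}

\section{The limit equation}\label{sec:limit}

By the symmetry $\psi\mapsto-\psi$ it suffices to study large positive $\beta$.
We say that the solution is \emph{concentrated} when $\beta\ge\beta_*$, where $\beta_*=\beta_*(K)$ is large.
In that case put $\mu=2/\beta$.
Since $|g|_1\le Cr^2$, there is a unique $\lambda\in(\mu/2,2\mu)$ with $\psi(t,\lambda)=\pi/2$, and
\begin{equation}\label{lam}
|\lambda/\mu-1|\le C|g(t,\lambda)|\le C\lambda^2,\qquad
\psi'(t,\lambda)=1+O(\lambda^2),\qquad|\pt\lambda|\le2h .
\end{equation}
The last bound follows from $\pt\lambda=-\lambda\,\pt\psi/\psi'$ at $r=\lambda$.
By \eqref{bounds}, $\lambda$ is uniformly $\frac34$-H\"older in time.
So there is $\tau_*(K)\in(0,1)$ such that a solution with $\beta(t_0)\ge8\beta_*$ stays concentrated on $[t_0,t_0+\tau_*]\cap[0,T)$.

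The function $\tp=\pi-\psi$ also solves \eqref{eq}.
It is close to $Q_\lambda=2\arctan(\lambda/r)$ near the origin.
Fix a cutoff $\chi$ with $\chi=1$ for $r\le\frac14$ and $\chi=0$ for $r\ge\frac12$, and put $Z=2\chi/r$.
We define an operator in $\cH$ by
\[
Aw=r^{-4}Pw,\qquad\cD(A)=\{\kappa Z+v:\ \kappa\in\C,\ v\in r^2H^4\text{ clamped}\},
\]
and write $\kappa(w)$ for the coefficient of $Z$.

\begin{lemma}\label{operator}
The operator $A$ is positive and self-adjoint, with compact inverse.
For $w=\kappa Z+v\in\cD(A)$ the norm $\|Aw\|$ is equivalent to $|\kappa|+\|r^{-2}v\|_{H^4}$, the norm $\|A^{1/2}w\|$ is equivalent to $|\kappa|+\|v\|_{H^2}$, and
\begin{equation}\label{trace}
4|\kappa(w)|^2\le\sup|rw|^2\le\|w\|\,\|A^{1/2}w\| .
\end{equation}
Infinitely many eigenvalues of $A$ have an eigenfunction with $\kappa\ne0$.
\end{lemma}

\begin{proof}
The function $y=w'+w$ lies in $r^2H^3$, and $P=(\ps-1)(\ps^2-9)(\ps+1)$.
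Since $w=O(1/r)$, integration by parts produces no boundary terms.
So $A$ is symmetric, and
\[
\langle Aw,w\rangle=\int(|y'|^2+9|y|^2)\,ds .
\]
It is onto by (P), because we can meet the two conditions at $r=1$ by adding multiples of $r^3$ and $1/r$.
Hence $A$ is self-adjoint.
The open mapping theorem gives the first equivalence, and with it the compactness of $A^{-1}$.

We have $(rw)'=ry$ and $rw\to2\kappa$ as $r\to0$, which gives \eqref{trace}.
The second equivalence follows from \eqref{trace} and $\int|v'+v|^2\,ds=\int(|v'|^2+|v|^2)\,ds$.
If the last claim failed, $\kappa$ would be bounded in the norm of $\cH$.
But $\chi(r/\delta)Z$ has $\kappa=1$ and norm $O(\delta)$.
\end{proof}

Let $b$ be a smooth function which vanishes for $r\le\frac12$ and has the same two boundary values as $\tp$.
We choose it to depend linearly on those values.
The \emph{limit equation} is
\begin{equation}\label{model}
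\pt w+Aw+N(w)=0,\qquad N(w)=r^{-4}\big(Pb+\cN(b+w-\kappa(w)Z)\big).
\end{equation}
We solve it for complex times in the discs
\[
\Omega_\tau=\{t\in\C:|t-\tau|<\tau\}.
\]
Initial values are attained along rays from $0$, in the norm $\|A^{1/2}\cdot\|$.

\begin{lemma}\label{holo}
Given $R$, and after decreasing $\tau_*$, there are $R_1$ and $C$ with the following properties.
\begin{enumerate}
\item If $\|Aw_0\|\le R$, then \eqref{model} has a holomorphic solution $t\mapsto S(t)w_0\in\cD(A)$ on $\Omega_{\tau_*}$, with initial value $w_0$ and $\|AS(t)w_0\|\le R_1$.
For real $t$ we have $\|A^{1/2}(S(t)w_0-w_0)\|\le C\sqrt t$.
The quotient $(S(t)w_0-w_0)/t$ is bounded by $C$ in $\cH$, and tends to $-Aw_0-N(w_0)$ as $t\searrow0$.
\item Let $w_1,w_2$ be holomorphic solutions on $\Omega_\tau$, $\tau\le\tau_*$, with $\|Aw_i\|\le R_1$. If their initial values differ by $d_0$, then
\[
|\kappa(w_1(t)-w_2(t))|\le C\min\big\{\|A^{1/2}d_0\|,\ (\Re t)^{-5/16}\|A^{-1/16}d_0\|\big\}.
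\]
\item If $b=0$, then $|\kappa(S(t)w_0-e^{-tA}w_0)|\le C\|A^{1/2}w_0\|^2$ on $\Omega_{\tau_*}$.
\end{enumerate}
\end{lemma}

The proof is in the Appendix.

We now replace the bubble of a concentrated solution by its pole.
The cutoff $\eta=1-\chi(r/(4\lambda))$ vanishes for $r\le\lambda$ and equals $1$ for $r\ge2\lambda$.
Set
\begin{equation}\label{wdef}
\varphi=\eta\,(\tp-\chi Q_\lambda),\qquad w=\lambda Z+\varphi-b .
\end{equation}

\begin{proposition}\label{residual}
While the solution is concentrated, $\kappa(w)=\lambda$ and $\|Aw\|\le C$.
For $t>0$ the error $f=\pt w+Aw+N(w)$ lies in $\cH$, and
\[
\|A^{-1/16}f\|\le Cm\lambda .
\]
\end{proposition}

\begin{proof}
Fix $\gamma=23/8$.
We have $\varphi=\eta(Q_\mu-Q_\lambda-g)+(1-\chi)Q_\lambda$.
By \eqref{lam}, $|Q_\mu-Q_\lambda|_4\le C|g(t,\lambda)|\lambda/r$ for $r\ge\lambda$.
So Proposition \ref{apriori} gives
\begin{equation}\label{phi}
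\|r^{-2}\varphi\|_{H^4}\le C,\qquad\|r^{-\gamma}\varphi\|_{H^4}\le Cm .
\end{equation}
This proves the first two claims.
Subtracting the equation for $\tp$, we find
\[
f=\pt(w-\tp)+r^{-4}\big(\lambda PZ+F(\varphi)-F(\tp)\big).
\]
For the first term we use
\[
w+b-\tp=\chi\,(2\lambda/r-Q_\lambda)-(1-\eta)(\tp-Q_\lambda).
\]
By \eqref{lam}, the time derivative of this is bounded by $Chr^{-1}\min(1,\lambda^2/r^2)$.
Its norm in $\cH$ is at most $Ch\lambda$.
For the second term we consider three regions.

For $r\le2\lambda$ we have $PZ=0$.
The function $r^{-4}F(\tp)=\pt\psi$ has norm at most $Ch\lambda$ there.
The function $r^{-4}F(\varphi)$ vanishes for $r\le\lambda$, and has norm at most $Cm\lambda^{\gamma-2}$ on $[\lambda,2\lambda]$ by \eqref{phi}.

For $2\lambda\le r\le\frac14$ we have $PZ=0$, $\tp=Q_\lambda+\varphi$ and $F(Q_\lambda)=0$.
Since $\cN$ vanishes to third order,
\begin{align*}
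|F(\varphi)-F(\tp)|&=|\cN(\varphi)+\cN(Q_\lambda)-\cN(Q_\lambda+\varphi)|\\
&\le C\big(|Q_\lambda|_2^2|\varphi|_2+|Q_\lambda|_2|\varphi|_2^2\big)
\le C\big(m\lambda^2r^{\gamma-2}+\lambda r^3\big).
\end{align*}

For $r\ge\frac14$ we have $\tp-\varphi=\chi Q_\lambda$, and the second term is $O(\lambda)$.

Altogether $f=f_1+f_2$, where
\[
\|f_1\|\le Cm\lambda,\qquad\|f_2\|\le Cm\lambda^{\gamma-2},\qquad\int r^3|f_2|\,ds\le Cm\lambda^{\gamma-1}.
\]
By \eqref{trace} and duality, the last bound gives $\|A^{-1/2}f_2\|\le Cm\lambda^{\gamma-1}$.
Hence
\[
\|A^{-1/16}f_2\|\le\|f_2\|^{7/8}\|A^{-1/2}f_2\|^{1/8}\le Cm\lambda^{\gamma-2+1/8}=Cm\lambda .\qedhere
\]
\end{proof}

From now on Lemma \ref{holo} is used with $R=R(K)$ equal to this bound for $\|Aw\|$.

\section{Quantization of the rate}\label{sec:rates}

Fix a reference time $T_0$ and $\tau_0\le\tau_*$.
Suppose that the solution is concentrated on $[T_0-\tau_0,t_1)$, where $t_1\le T_0$.
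The variables $\tau,\tau_1,\sigma$ range over $(T_0-t_1,\tau_0]$.
Put $\ell(\tau)=\lambda(T_0-\tau)$ and
\[
\Lambda_\tau(\zeta)=\kappa\big(S(\tau-\zeta)\,w(T_0-\tau)\big)=\sum_{j\ge0}a_j(\tau)\zeta^j,\qquad|\zeta|<\tau .
\]
Thus $\Lambda_\tau(\zeta)$ is the scale at time $T_0-\zeta$ that the limit equation predicts from the state at time $T_0-\tau$.
The function $\Lambda_\tau$ is holomorphic, has real coefficients, and is bounded by a constant $C_0(K)$.
Its radial limit at $\zeta=\tau$ is $\Lambda_\tau(\tau)=\ell(\tau)$.

For a holomorphic function $H$, let $\Pi_nH$ be its Taylor polynomial at $0$ of degree less than $n$, and let $R_nH=H-\Pi_nH$.
Put
\[
\cK(x)=|1-x|^{-2/3}(1+x)^{-1/3},\qquad\nu(\sigma)=C_1\,m(T_0-\sigma)\,\sigma^{-5/16}.
\]

\begin{lemma}\label{taylor}
There is a constant $C_1=C_1(K)$ such that, for all $j,n\ge0$, the function $a_j$ is locally absolutely continuous and
\begin{align}
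\label{coef}|\partial_\sigma a_j(\sigma)|&\le\nu(\sigma)\ell(\sigma)\sigma^{-j},\\
\label{rem}|R_n\Lambda_\tau(\tau)-R_n\Lambda_{\tau_1}(\tau)|&\le\tau^n\int_\tau^{\tau_1}\nu(\sigma)\cK(\tau/\sigma)\frac{\ell(\sigma)}{\sigma^n}\,d\sigma\qquad(\tau<\tau_1),\\
\label{pol}|\Pi_n\Lambda_\tau(\tau)-\Pi_n\Lambda_{\tau_1}(\tau)|&\le\tau^n\int_{\tau_1}^\tau\nu(\sigma)\cK(\tau/\sigma)\frac{\ell(\sigma)}{\sigma^n}\,d\sigma\qquad(\tau_1<\tau).
\end{align}
Moreover, for all $\tau$ and $\tau_1$,
\begin{equation}\label{small}
\int_{\sigma<\tau_1}\nu(\sigma)\big(1+\max(1,\tau/\sigma)\,\cK(\tau/\sigma)\big)\,d\sigma\le C\tau_1^{7/16}.
\end{equation}
\end{lemma}

\begin{proof}
Let $t_0=T_0-\sigma>0$, and let $\delta>0$ be small.
On $\Omega_{\sigma-\delta}$ we compare the solutions $S(t)w(t_0+\delta)$ and $S(t+\delta)w(t_0)$.
Their initial values differ by $\delta f(t_0)+o(\delta)$ in $\cH$, and this difference is $O(\delta)$ locally uniformly in $t_0$.
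By Lemma \ref{holo}(2), $\Lambda_\sigma(\zeta)$ is locally Lipschitz in $\sigma$, locally uniformly in $\zeta$.
By Vitali's theorem, for almost every $\sigma$ the derivative $H_\sigma=\partial_\sigma\Lambda_\sigma$ exists and is holomorphic on $|\zeta|<\sigma$.
Lemma \ref{holo}(2) and Proposition \ref{residual} give
\[
|H_\sigma(\zeta)|\le Cm(T_0-\sigma)\,\ell(\sigma)\,(\sigma-\Re\zeta)^{-5/16}.
\]
If $T_0=\tau_0$, the endpoint $\sigma=\tau_0$ is included below by continuity.

On a circle $\zeta=\rho e^{i\theta}$, with $\rho<\sigma$ and $|\theta|\le\pi$, we have $\sigma-\Re\zeta\ge\sigma\theta^2/C$.
Since $|\theta|^{-5/8}\in L^{3/2}(-\pi,\pi)$,
\begin{equation}\label{hardy}
\|H_\sigma(\rho e^{i\theta})\|_{L^{3/2}(d\theta)}\le Cm(T_0-\sigma)\,\ell(\sigma)\,\sigma^{-5/16}.
\end{equation}
Cauchy's formula for the coefficients gives \eqref{coef}.
Next, the integral
\[
\frac1{2\pi i}\oint_{|\zeta|=\rho}\Big(\frac\tau\zeta\Big)^n\frac{H_\sigma(\zeta)}{\zeta-\tau}\,d\zeta
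\]
equals $R_nH_\sigma(\tau)$ if $\tau<\rho$, and $-\Pi_nH_\sigma(\tau)$ if $\tau>\rho$.
Let $\rho\nearrow\sigma$, and use H\"older's inequality with \eqref{hardy} and $\|(e^{i\theta}-x)^{-1}\|_{L^3(d\theta)}\le C\cK(x)$.
In both cases we get the bound $\nu(\sigma)\ell(\sigma)(\tau/\sigma)^n\cK(\tau/\sigma)$, with $C_1$ independent of $n$.
Integration in $\sigma$ gives \eqref{pol} and \eqref{rem}.
For \eqref{rem} we first evaluate at a real $\zeta<\tau$, and then let $\zeta\nearrow\tau$ by dominated convergence.

Finally, $\max(1,x)\cK(x)\le C(1+|1-x|^{-2/3})$, and $m$ is bounded in $L^4$ on intervals of length one.
So the left side of \eqref{small} is at most
\[
C\Big(\int_0^{\tau_1}\sigma^{-5/12}\big(1+|1-\tau/\sigma|^{-8/9}\big)\,d\sigma\Big)^{3/4}\le C\tau_1^{7/16}.\qedhere
\]
\end{proof}

We record the case $j=0$, $T_0=t$ of \eqref{coef}.
If the solution is concentrated on $[t_0,t]$ and $t-t_0\le\tau_*$, then
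\begin{equation}\label{real}
\big|\lambda(t)-\kappa\big(S(t-t_0)w(t_0)\big)\big|\le C(t-t_0)^{7/16}\sup_{[t_0,t]}\lambda .
\end{equation}

\subsection*{Proof of Theorem \ref{main}}
Part (1) and the convergence of $g$ are contained in Proposition \ref{apriori}.
Let $T<\infty$ and, without loss of generality, $\beta\to+\infty$.
Take $T_0=t_1=T$.
Choose $\tau_0$ so small that the solution is concentrated on $[T-\tau_0,T)$, and that the right side of \eqref{small} is at most $\frac12$ for $\tau_1=\tau_0$.
By Cauchy's estimates and the Schwarz lemma,
\begin{equation}\label{schwarz}
|R_n\Lambda_{\tau_0}(\zeta)|\le(n+1)C_0|\zeta/\tau_0|^n .
\end{equation}
Consider the statement
\begin{equation}\tag{I$_n$}
a_j(0+)=0\ \text{ for }j<n,\qquad\ell(\tau)\le2(n+1)C_0(\tau/\tau_0)^n\ \text{ for }0<\tau\le\tau_0 .
\end{equation}
It holds for $n=0$.

Assume (I$_n$).
By \eqref{coef} and \eqref{small}, the limit $c_n=a_n(0+)$ exists, and
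\begin{equation}\label{cn}
|a_n(\tau)-c_n|\le C(n,\tau_0)\tau^{7/16}.
\end{equation}
Write $\ell(\tau)=\Pi_n\Lambda_\tau(\tau)+R_n\Lambda_\tau(\tau)$.
We use \eqref{pol} with its lower limit tending to zero, together with \eqref{rem} and \eqref{small}.
For $\tau<\tau_1$ this gives
\[
\tau^{-n}|\ell(\tau)-R_n\Lambda_{\tau_1}(\tau)|\le C(n,\tau_0)\tau_1^{7/16}.
\]
As $\tau\to0$ we have $\tau^{-n}R_n\Lambda_{\tau_1}(\tau)\to a_n(\tau_1)$.
Letting $\tau_1\to0$ afterwards, we conclude that
\begin{equation}\label{limit}
\lim_{\tau\to0}\tau^{-n}\ell(\tau)=c_n .
\end{equation}

Next we show that (I$_n$) and $c_n=0$ imply (I$_{n+1}$).
By \eqref{rem}, \eqref{pol} and \eqref{schwarz}, all with $n+1$ in place of $n$,
\[
\frac{\ell(\tau)}{\tau^{n+1}}\le\frac{(n+2)C_0}{\tau_0^{n+1}}+\int_0^{\tau_0}\nu(\sigma)\cK(\tau/\sigma)\frac{\ell(\sigma)}{\sigma^{n+1}}\,d\sigma .
\]
For $\eps>0$ the number $M_\eps=\sup_\tau\ell(\tau)\tau^{-n}(\tau+\eps)^{-1}$ is finite by (I$_n$).
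Multiply the last inequality by $\tau/(\tau+\eps)$, and note that
\[
\frac{\tau(\sigma+\eps)}{\sigma(\tau+\eps)}\le\max(1,\tau/\sigma).
\]
Then \eqref{small} gives $M_\eps\le(n+2)C_0\tau_0^{-n-1}+\frac12M_\eps$.
Letting $\eps\to0$ proves (I$_{n+1}$).

If (I$_n$) held for every $n$, then $\ell$ would vanish on $(0,\tau_0)$, because $\tau_0$ does not depend on $n$.
But $\ell>0$.
So there is a first $k$ with $c_k\ne0$.
By \eqref{limit}, $\lambda(t)/(T-t)^k\to c_k>0$, and $k\ge1$ because $\lambda\to0$.
Since $\beta\lambda\to2$ by \eqref{lam}, the theorem holds with $c_*=2/c_k$.\qed

\section{Existence, stability and genericity}\label{sec:further}

To obtain order $k$ we choose the data so that $a_0,\dots,a_{k-1}$ vanish at a prescribed time.

\subsection*{Proof of Theorem \ref{exist}}
Here $b=0$.
We take $K=17$; by \eqref{bog} a whole bubble has $E=16$.
By Lemma \ref{operator} there are real eigenfunctions $e_0,\dots,e_k$ of $A$, with distinct eigenvalues $\alpha_i$ and $\kappa(e_i)=1$.
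Inverting a Vandermonde matrix, we find real combinations $V_0(\zeta),\dots,V_k(\zeta)$ of the functions $e^{\alpha_i\zeta}e_i$ such that
\[
\kappa(V_j(\zeta))=\zeta^j+O(|\zeta|^{k+1}).
\]
We fix a small $\tau_0$ depending on $k$, set $T_0=\tau_0$, and then take $\eps>0$ small.
We use the $\ell^1$ norm on $\R^k$.
For $\xi\in\R^k$ with $|\xi|\le2$, put
\[
w_\xi=V_k(\tau_0)+\frac1{10}\sum_{j=0}^{k-1}\xi_j\tau_0^{k-j}V_j(\tau_0).
\]
Then $\kappa(w_\xi)\ge\tau_0^k/2$.
Our initial data are
\[
\pi-\psi_0=\chi Q_\mu+\eps\big(w_\xi-\kappa(w_\xi)Z\big),\qquad\mu=\eps\kappa(w_\xi).
\]
They lie in $\cY$ and have $\beta=2/\mu$.
As $\eps\to0$ we have $E(\psi_0)\to16$, and $D(\psi_0)=O(\eps)$ because $F(Q_\mu)=0$.
So the solution stays concentrated on $[0,\tau_0]$ for as long as it exists.

By \eqref{lam}, \eqref{wdef} and Lemma \ref{operator}, $\|A^{1/2}(w(0)-\eps w_\xi)\|=O(\eps^2)$.
Lemma \ref{holo}(3) now gives, uniformly for $|\zeta|<\tau_0$,
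\[
\eps^{-1}\Lambda_{\tau_0}(\zeta)=\kappa(V_k(\zeta))+\frac1{10}\sum_{j<k}\xi_j\tau_0^{k-j}\kappa(V_j(\zeta))+O(\eps).
\]
Define $X(\tau)\in\R^k$ by $X_j=10\eps^{-1}\tau^{j-k}a_j(\tau)$ for $0\le j<k$.
Applying Cauchy's estimates and the Schwarz lemma to the error $O(\eps)$, we get
\[
X(\tau_0)=\xi+O(\eps),\qquad|R_k\Lambda_{\tau_0}(\tau)-\eps\tau^k|\le\tfrac1{10}\eps\tau^k\quad(0<\tau\le\tau_0).
\]

Suppose that $|X|\le3$ on $[\tau,\tau_0]$.
Then $|\Pi_k\Lambda_\tau(\tau)|\le\frac3{10}\eps\tau^k$, and \eqref{rem} and \eqref{small} give
\[
\Big|\frac{\ell(\tau)}{\eps\tau^k}-1\Big|\le\frac25+C\tau_0^{7/16}\sup_{\tau\le\sigma\le\tau_0}\frac{\ell(\sigma)}{\eps\sigma^k}.
\]
For small $\tau_0$ it follows that
\begin{equation}\label{trap}
\tfrac12\eps\tau^k\le\ell(\tau)\le\tfrac32\eps\tau^k .
\end{equation}
In particular the solution cannot blow up at a positive value of $\tau$ while $|X|\le3$.

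By \eqref{coef} and \eqref{trap}, $-\partial_\tau|X|\ge|X|/\tau-15k\nu$.
Put $\omega(\tau)=\exp\big(60k\int_\tau^{\tau_0}\nu\big)$, which lies in $[1,2]$ for small $\tau_0$.
Then, as long as $|X|\le3$,
\begin{equation}\label{exit}
-\partial_\tau(\omega|X|)\ge\omega|X|/\tau>0\qquad\text{wherever }|X|\ge\tfrac14 .
\end{equation}
Both $X$ and $\omega$ are continuous in $(\xi,\tau)$, by Lemmas \ref{local} and \ref{holo}(2) and the bound \eqref{bounds}.

Suppose that for every $\xi$ there is a largest $\tau(\xi)\in(0,\tau_0]$ at which $\omega|X|\ge1$.
By \eqref{exit} this exit time is continuous in $\xi$.
It equals $\tau_0$ when $|\xi|=2$.
So $\xi\mapsto X(\tau(\xi))$ is a continuous map from the ball $|\xi|\le2$ into $\R^k\setminus\{0\}$, which is close to the identity on the boundary.
This contradicts Brouwer's theorem.

Hence for some $\xi$ we have $\omega|X|<1$ throughout.
By \eqref{trap} this solution blows up at $T=\tau_0$ with order $k$.
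Restarting it at a small positive time gives smooth data.\qed

\medskip
For genericity we need to control the linearized flow up to the singular time.

\begin{lemma}\label{variation}
Let the solution be concentrated on $[t_0,T)$, where $0<t_0<T\le t_0+1$, and suppose that
\[
\|\pt\psi(t_0)\|_*+\int_{t_0}^T|\log\lambda|^{10}\,dt\le M .
\]
Then every solution $z\in C^1([t_0,T);\cY_0)$ of \eqref{lin} satisfies
\[
\|z(t_2)\|_*^2+\int_{t_1}^{t_2}\|\pt z\|^2\,dt\le C(K,M)\|z(t_1)\|_*^2,\qquad t_0\le t_1\le t_2<T .
\]
\end{lemma}

The proof is in the Appendix.

\begin{lemma}\label{dense}
For $0<t_1<T$, the values $z(t_1)$ of the solutions of \eqref{lin} with $z(0)\in\cY_0$ are dense in $H_0^2$.
\end{lemma}

\begin{proof}
Let $A_0=r^{-4}P$ be the positive self-adjoint operator with form domain $H_0^2$.
On $[0,t_1]$ we have $|\psi|_2\le C(t_1)r$.
So $r^{-4}(L_\psi-P)$ is symmetric and uniformly bounded from $H_0^2$ to $\cH$.
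The adjoint of \eqref{lin} is, after reversing time, an equation of the same type.
We use the backward uniqueness theorem of \cite{BT}: a strong solution of $\|\pt v+A_0v\|\le C\|A_0^{1/2}v\|$ which vanishes at some time vanishes at all earlier times.
Applied to the adjoint equation, it shows that the propagator $U(t,0)$ of \eqref{lin} maps $\cY_0$ onto a dense subspace of $\cH$, for every $t\le t_1$.
Finally, $U(t_1,t)$ is bounded from $\cH$ to $H_0^2$ for $t<t_1$.
For $v\in H_0^2$ we have $U(t_1,t)v\to v$ in $H_0^2$ as $t\nearrow t_1$, and the lemma follows.
\end{proof}

\subsection*{Proof of Theorem \ref{generic}}
A single $K$ works for all data near a given $\psi_0$.
As before we assume that $\beta\to+\infty$.

{\bf Stability.}
Let $\psi_0\in\cB_1$, and use the notation of the proof of Theorem \ref{main}.
Since $\ell(\sigma)\le C\sigma$, estimate \eqref{coef} gives $a_0(\tau)=o(\tau)$ and $a_1(\tau)\to c_1>0$ as $\tau\to0$.
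Uniformly in $j\ge2$, it also gives
\[
|a_j(\tau)|\tau^j\le C_0(\tau/\tau_0)^2+C\tau\int_\tau^{\tau_0}\nu(\sigma)\frac\tau\sigma\,d\sigma=o(\tau).
\]
Thus $\Lambda_\tau(\zeta)=c_1\zeta+o(\tau)$ for $|\zeta|\le\tau/2$.
By \eqref{real}, $|\Lambda_\tau|\le C\tau$ on $[0,\tau]$ as well.

Fix a small $\tau$.
Suppose that a solution $\hat\psi$, with data very close to $\psi_0$, exists on $J=[T-\tau,T+\tau/2]$.
It is concentrated on $J$.
By Lemma \ref{holo}(2), its prediction from time $T-\tau$ is as close to $\Lambda_\tau$ as we wish.
So \eqref{real} gives first $\sup_J\hat\lambda\le C\tau$, and then
\[
\hat\lambda(T+\tau/2)\le-c_1\tau/2+o(\tau)<0,
\]
which is absurd.
Together with lower semicontinuity, this shows that $\hat T\to T$ as $\hat\psi_0\to\psi_0$.

We now run the proof of Theorem \ref{main} for $\hat\psi$, with one fixed small $\tau_0$.
Statement (I$_1$) holds for every singular solution, so \eqref{cn} holds uniformly for $n=1$.
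For fixed $\tau$ we have $\hat a_1(\tau)\to a_1(\tau)$.
Hence $\hat c_1\to c_1>0$.
So $\cB_1$ is open, and $T$ and $c_*$ are continuous on it.

{\bf Genericity.}
By Lemma \ref{local} and Fatou's lemma, the sets
\[
\mathcal C_n=\Big\{\psi_0\in\cY\setminus\cB_1:\ T\le n,\ \int_0^T\log^{10}(2+|\beta|)\,dt\le n\Big\}
\]
are closed.
By Theorem \ref{main} their union is $\bigcup_{k\ge2}\cB_k$.
Suppose that some $\mathcal C_n$ has nonempty interior.
By Baire's theorem, the semicontinuous function $T$ is continuous at some interior point $\psi_0$.
So there are $t_0$ and $M$ such that Lemma \ref{variation} applies to all solutions with data near $\psi_0$.

Let $t_1=T-\tau$ with $\tau$ small, and set
\[
z_1=\frac{\chi\sin q}{\mu}=\frac{2r\chi}{r^2+\mu^2}\qquad\text{at time }t_1 .
\]
Then $\|z_1\|_*\le C$, because $(\ps-\cos q)\sin q=0$.
By Lemma \ref{dense} there is $z_0\in\cY_0$ whose linearized evolution is within $\tau$ of $z_1$ in $H^2$ at time $t_1$.
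Let $\psi^\theta$ be the solution with data $\psi_0+\theta z_0$, let $T(\theta)$ be its blowup time, and let $z=\partial_\theta\psi^\theta$.
For small $|\theta|$ we have $T(\theta)\le T+\tau$.
By Lemma \ref{variation} and the H\"older continuity of $\lambda$,
\[
\|z\|_*\le C,\qquad\|z-z_1\|\le C\sqrt\tau,\qquad\lambda^\theta\le C\tau^{3/4}\qquad\text{on }[t_1,T(\theta)),
\]
with $C$ independent of $\tau$.

At such a time consider $W=z\,(r^2+\mu^2)/(2r)$, where $\mu$ and $\lambda$ now belong to $\psi^\theta$.
It satisfies $W'=y\,(r^2+\mu^2)/(2r)$.
So for $\rho\le\frac18$ its oscillation on $\lambda\le r\le2\rho$ is at most $C\rho$.
For fixed $\rho$, its mean over $[\rho,2\rho]$ tends to $1$ as $\tau\to0$.
Choosing first $\rho$ and then $\tau$ small, we get $W(\lambda)\ge\frac34$.
By \eqref{lam},
\[
\partial_\theta\lambda^\theta(t)=-\frac{\lambda\,z(t,\lambda)}{(\psi^\theta)'(t,\lambda)}\le-\frac12,\qquad t_1\le t<T(\theta).
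\]

Let $\theta_1<\theta_2$ be small.
The function $T$ attains its minimum over $[\theta_1,\theta_2]$.
It cannot do so at a point $\theta<\theta_2$, since then $\lambda^{\theta_2}\le\lambda^\theta-\frac12(\theta_2-\theta)$ would become negative before $T(\theta)$.
So $T$ is strictly decreasing.
Letting $t\nearrow T(\theta_2)$, we obtain
\[
\tfrac12(\theta_2-\theta_1)\le\lambda^{\theta_1}(T(\theta_2))\le C(\theta_1)\big(T(\theta_1)-T(\theta_2)\big)^2 .
\]
The second inequality holds because $\psi^{\theta_1}$ has order at least two.
A monotone function is differentiable almost everywhere.
Taking $\theta_1$ to be a point of differentiability of $T$, and letting $\theta_2\searrow\theta_1$, we reach a contradiction.
Hence every $\mathcal C_n$ is nowhere dense.\qed

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\begin{proof}[Proof of Lemma \ref{local}]
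The form $\int(z''^2+10z'^2+9z^2)\,ds$ on $H_0^2$ defines a positive self-adjoint operator $A_0=r^{-4}P$ in $\cH$.
Its domain is $\cY_0$, by (P).
We have $\cY_0\subset r^\gamma H^4$ for all $\gamma<1$.
So interpolation gives $\cD(A_0^\alpha)\subset r^{3/4}H^3$ for some $\alpha<1$.
Since $\cN$ vanishes to third order and $\frac94>2$, the map $r^{-4}\cN:r^{3/4}H^3\to\cH$ is smooth, with derivatives bounded on bounded sets.

Subtract from $\psi$ a fixed function which carries the boundary values and vanishes near $r=0$.
Then \eqref{eq} is a semilinear equation with a sectorial operator and a smooth nonlinearity on $\cD(A_0^\alpha)$.
The standard theory of such equations \cite[Chapter 3]{Henry} gives the statements about $\psi$.
For $t>0$, the map $u=\Upsilon(\psi)$ and all its time derivatives lie in $H^4(B^4)\cap W^{2,\infty}(B^4)$.
Since $|u|=1$, the term $\Delta^2u\cdot u$ is bilinear in $(\nabla u,\nabla^3u)$ plus quadratic in $\nabla^2u$.
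Elliptic bootstrapping then shows that $u$ is smooth.
\end{proof}

\begin{proof}[Proof of Lemma \ref{holo}]
The map $N:\cD(A)\to\cH$ is holomorphic and bounded on bounded sets.
If $\|Aw\|\le R_1$, then $|b+w-\kappa(w)Z|_2\le C(R_1)r^2$.
So Lemma \ref{operator} gives
\begin{equation}\label{lip}
\|dN(w)v\|\le C(R_1)\|A^{1/2}v\| .
\end{equation}
For $t\in\Omega_\tau$ write $x=\Re t$, so that $|t|^2<2\tau x$.
Put
\[
\mathcal Iv(t)=t\int_0^1e^{-(1-\theta)tA}v(\theta t)\,d\theta .
\]
This is Duhamel's integral along a ray, and it preserves holomorphy.
By self-adjointness, $\|A^\alpha e^{-tA}\|\le Cx^{-\alpha}$ for $0\le\alpha\le1$.
Therefore, if $\|v(t)\|\le x^{-a}$ with $0\le a<1$, then for $\alpha\in\{0,\frac12\}$,
\begin{equation}\label{duh}
\|A^\alpha\mathcal Iv(t)\|\le C|t|x^{-a-\alpha}\le C\sqrt\tau\,x^{1/2-a-\alpha}.
\end{equation}

(1) Consider the holomorphic maps $w:\Omega_{\tau_*}\to\cD(A)$ with initial value $w_0$ and
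\[
\|Aw\|\le R_1,\qquad x^{1/2}\|A^{1/2}\pt w\|\le R_1 .
\]
By weak compactness they form a complete metric space under $\sup\|A^{1/2}\cdot\|$.
Integrating along rays gives $\|A^{1/2}(w-w_0)\|\le2R_1|t|x^{-1/2}$.
So $\|N(w)\|\le C(R)+C(R_1)\sqrt{\tau_*}$.
The map $\Phi w=e^{-tA}w_0-\mathcal IN(w)$ satisfies
\[
\pt\Phi w=-e^{-tA}(Aw_0+N(w_0))-\mathcal I\big(dN(w)\pt w\big),\qquad A\Phi w=-\pt\Phi w-N(w).
\]
By \eqref{lip} and \eqref{duh} with $a=\frac12$,
\[
\|\pt\Phi w\|+\|A\Phi w\|+x^{1/2}\|A^{1/2}\pt\Phi w\|\le C(R)+C(R_1)\sqrt{\tau_*}.
\]
Choose $R_1$ large and then $\tau_*$ small.
Then $\Phi$ maps the space into itself, and it is a contraction by \eqref{duh} with $a=0$.
Its fixed point is $S(t)w_0$.
The claims for real $t$ follow from the bounds above and the formula for $\pt\Phi w$, whose second term is $O(\sqrt t)$ in $\cH$.

(2) The difference $d=w_1-w_2$ satisfies $d=e^{-tA}d_0-\mathcal I(N(w_1)-N(w_2))$.
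Apply \eqref{lip} and \eqref{duh} with $a=0$ and with $a=\frac9{16}$, and absorb the small term.
This gives
\[
\|A^{1/2}d\|\le C\|A^{1/2}d_0\|,\qquad x^{1/16}\|d\|+x^{9/16}\|A^{1/2}d\|\le C\|A^{-1/16}d_0\| .
\]
Now use \eqref{trace}.

(3) If $b=0$, comparison with the zero solution gives $\|A^{1/2}S(t)w_0\|\le C\|A^{1/2}w_0\|$.
Since $|\cN(v)|\le C|v|_1^2|v|_2$ on bounded sets, we have $\|N(w)\|\le C(R_1)\|A^{1/2}w\|^2$.
Apply \eqref{duh} with $a=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{variation}]
Put $\Gamma=m|\log\lambda|^{5/2}$.
Then $\int_{t_0}^T\Gamma^2\,dt\le C(K,M)$.
We use the pointwise bounds
\begin{equation}\label{point}
|g|_2\le Cm\,r^3(1+|s|)^{3/2},\qquad|z|_1\le C\|z\|_*/(r+\mu).
\end{equation}
The first is \eqref{decay} with $3-\gamma=(1+|s|)^{-1}$.
The second follows from \eqref{sup} for $r\ge\mu$.
For $r<\mu$ it follows by integrating $(z/\sin q)'=y/\sin q$ from $r=\mu$, since $r/\mu\le\sin q\le2r/\mu$ there.

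Because $F$ is odd and $\pi$-periodic,
\[
|(L_\psi-L_q)z|\le C(|\sin q|+|g|_2)\,|g|_2\,(|z|+|y|_1).
\]
So \eqref{lin}, \eqref{bounds} and \eqref{point} give $\|r^{-2}L_qz\|_{L^2}\le\|\pt z\|+C\Gamma\|z\|_*$.
We have $y\in r^2H^3$, since $z\in\cY_0$.
Apply to $\chi y$ the estimates for the two left factors in \eqref{fact}, from the proof of Lemma \ref{linear}.
On $r\ge\frac14$, use \eqref{lin} as an ordinary differential equation to bound $z$ in $H^4$.
The result is
\begin{equation}\label{yest}
\|r^{-2}y\|_{H^1}\le C\big(\|\pt z\|+\Gamma\|z\|_*\big).
\end{equation}

Let $z_1,z_2,z_3$ solve \eqref{lin}.
By \eqref{point},
\[
\big|(E'''(\psi)-E'''(q))[z_1,z_2,z_3]\big|\le C\int|g|_1\prod_i|z_i|_1\,ds\le C\Gamma\prod_i\|z_i\|_* .
\]
To estimate $E'''(q)$ we differentiate \eqref{bog}.
At $q$ we have $p=0$, and the first two variations of $p$ are $y_i$ and $z_iz_j\sin q$.
The first variation of $9+\psi'^2+3\psi'\sin\psi$ is $O(|\sin q|\,|z_i|_1)$.
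Summing over permutations $(i,j,l)$ of $(1,2,3)$, and using \eqref{sup}, we get
\begin{align*}
|E'''(q)[z_1,z_2,z_3]|&\le C\sum\int|\sin q|\,|y_i|_1|z_j|_1|z_l|_1\,ds\\
&\le C\sum\|r^{-2}y_i\|_{H^1}\|z_j\|_*\|z_l\|_* .
\end{align*}

By Lemma \ref{hessian}, $\mathcal Q(z)=E''(\psi)[z,z]+C_2\|z\|^2$ is comparable to $\|z\|_*^2$ for a large constant $C_2(K)$.
Along \eqref{lin},
\[
\frac d{dt}\mathcal Q(z)=-2\|\pt z\|^2+E'''(\psi)[\pt\psi,z,z]+2C_2\langle z,\pt z\rangle .
\]
The estimates for $E'''$, together with \eqref{yest} and Young's inequality, give
\[
\frac d{dt}\mathcal Q(z)+\|\pt z\|^2\le C\big(1+\Gamma^2+\|\pt\psi\|_*^2\big)\mathcal Q(z)+C\|\pt^2\psi\|\,\mathcal Q(z).
\]
The bracket is integrable in time by \eqref{bounds}.
First take $z=\pt\psi$.
The last term is then at most $\frac12\|\pt z\|^2+C\|\pt\psi\|_*^2\mathcal Q(z)$.
So Gronwall's inequality gives $\int_{t_0}^T\|\pt^2\psi\|^2\,dt\le C(K,M)$.
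A second application of Gronwall's inequality, now for general $z$, proves the lemma.
\end{proof}

\end{document}
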